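\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fG}{\mathfrak G}
\newcommand{\UT}{\operatorname{UT}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}\ }

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
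\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Arithmeticity of lattices in unipotent groups]
{On the arithmeticity of lattices in unipotent groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split unipotent group over a local field of positive characteristic, and let $\Gamma$ be any lattice in~$G$. We show that $G/Z(G)$ embeds algebraically as an open subgroup of a product of groups defined over global fields, in such a way that the image of~$\Gamma$ is commensurable with the integer points of this open subgroup. The open subgroup is needed: there are uncountably many lattices that are not virtually isomorphic to any arithmetic group. We also prove a superrigidity theorem for~$\Gamma$, and show that every isomorphism between two such lattices virtually extends, modulo the centers. There is no restriction on the characteristic or on the nilpotence class.
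\end{abstract}

\maketitle

\section{Introduction}

Informally, a lattice is arithmetic if it consists of the integer points of an algebraic group, and it is rigid if its isomorphisms are induced by isomorphisms of the ambient group. In a totally disconnected group one must allow for subgroups of finite index, so we begin by fixing the terminology.

\begin{defn}\ 
\begin{itemize}
\item A \emph{lattice} is a discrete, cocompact subgroup.
\item Two subgroups are \emph{commensurable} if their intersection has finite index in each.
\item A \emph{virtual isomorphism} of topological groups is a topological isomorphism between open subgroups of finite index.
\end{itemize}
\end{defn}

In a nilpotent Lie group, every lattice has both properties.

\begin{thm}[{Malcev \cite{Malcev}, \cite[Ch.~II]{RagBook}}]\label{Malcev}
Let $\Gamma$ be a lattice in a $1$-connected, nilpotent real Lie group~$G$.
\begin{enumerate}
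\item There are a unipotent $\mathbb Q$-group $\bH$ and an isomorphism $G\to\bH(\mathbb R)$ that takes $\Gamma$ to a group commensurable with $\bH(\mathbb Z)$.
\item Every isomorphism from $\Gamma$ to a lattice in another such group $G'$ extends to an isomorphism from $G$ to~$G'$.
\end{enumerate}
\end{thm}

Lifschitz and Witte \cite{LW} began the search for an analogue over local fields of positive characteristic. They proved that virtual automorphisms of \emph{arithmetic} lattices virtually extend in two families of groups of nilpotence class two: the Heisenberg groups in odd characteristic, and most members of a family of two-dimensional groups. They pointed out that a general theory was missing. Malcev's methods are unavailable, because there is no Lie correspondence, the lattices are infinitely generated torsion groups, and the commutator need not be bilinear for any scalar multiplication.

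We give analogues of both parts of Theorem~\ref{Malcev}, for all lattices in all split unipotent groups. Thus arithmeticity becomes a conclusion instead of a hypothesis.

\begin{notation}\ 
\begin{itemize}
\item $p$ is a prime, and $q$ always denotes a power of~$p$.
\item $F=\F_p((t))$ and $F^-=\F_p[t^{-1}]$.
\item $\UT_n$ is the group of upper unitriangular $n\times n$ matrices.
\item A \emph{split group} is a group $G=\bG(F)$, where $\bG$ is a split unipotent $F$-group. That is, $\bG$ has a composition series over~$F$ whose quotients are isomorphic to $\mathbb G_a$.
\end{itemize}
Every local field of characteristic~$p$ is a finite separable extension of~$F$. So, by restriction of scalars, split unipotent groups over all such fields are included.
\end{notation}

\begin{defn}
Each $x\in F$ can be written uniquely as $\sum_{k=0}^{q-1}t^kx_k^q$. We call the $x_k$ the \emph{Cartier coordinates} of~$x$ of level~$q$. A map $F^m\to F^n$ is \emph{C-polynomial} if it is given by polynomials in the Cartier coordinates of some level.

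A split unipotent group is an affine space, so we may speak of C-polynomial maps between split groups. The coordinates of level~$q$ identify $\bG(F)$ with $\bG^{[q]}(F)$, where the split unipotent group $\bG^{[q]}$ is the restriction of scalars of~$\bG$ along $x\mapsto x^q$. Hence a C-polynomial homomorphism is simply an algebraic homomorphism defined on some $\bG^{[q]}$.
\end{defn}

\begin{thm}\label{arith}
Let $\Gamma$ be a lattice in a split group~$G$. Then there exist
\begin{itemize}
\item finitely many global fields $K_i$ of characteristic~$p$, each with a finite, nonempty set $S_i$ of places,
\item for each $v\in S_i$, a continuous embedding of $F$ in $K_{i,v}$ that makes $K_{i,v}$ a finite separable extension of~$F$,
\item split unipotent $K_i$-groups $\bH_i$, and
\item a C-polynomial homomorphism $\phi\colon G\to H=\prod_i\prod_{v\in S_i}\bH_i(K_{i,v})$,
\end{itemize}
such that $\phi$ is an open map, its kernel is $Z(G)$, and
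$$\text{$\phi(\Gamma)$ is commensurable with $\phi(G)\cap\textstyle\prod_i\bH_i(\cO_{S_i})$.}$$
\end{thm}

Here $\cO_{S_i}$ is the ring of $S_i$-integers of~$K_i$. The fact that $\phi$ is algebraic is an essential part of the statement, especially when $G/Z(G)$ is abelian.

\begin{cor}\label{rigid}
Let $\Gamma$ and $\Gamma'$ be lattices in split groups $G$ and~$G'$, and let $\lambda\colon\Gamma\to\Gamma'$ be an isomorphism. Then $\lambda$ induces an isomorphism $\Gamma Z(G)/Z(G)\to\Gamma'Z(G')/Z(G')$, and this extends to a virtual isomorphism from $G/Z(G)$ to $G'/Z(G')$.
\end{cor}

The open subgroup $\phi(G)$ has no counterpart in Malcev's Theorem. It cannot be avoided, because the literal analogue of \ref{Malcev}(1) is false.

\begin{prop}\label{exotic}
The lattices in three-dimensional split groups fall into $2^{\aleph_0}$ virtual isomorphism classes. In particular, some of them are not virtually isomorphic to any product of $S$-arithmetic groups.
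\end{prop}

Theorem~\ref{arith} rests on a superrigidity theorem for arbitrary lattices.

\begin{defn}\label{sigmapoly}
Let $\Omega$ be an algebraically closed field of characteristic~$p$ that is complete for a nontrivial absolute value, and let $\sigma\colon F\to\Omega$ be a continuous embedding. A \emph{$\sigma$-polynomial} is an $\Omega$-linear combination of functions $\sigma\circ u$, where $u$ is an $F$-valued C-polynomial. Two embeddings are \emph{equivalent} if they differ by an integer power of the Frobenius automorphism $\Fr$ of~$\Omega$.
\end{defn}

\begin{thm}\label{super}
Let
\begin{itemize}
\item $\Gamma$ be a lattice in a split group~$G$,
\item $\rho\colon\Gamma\to\GL_n(\Omega)$ be any homomorphism, and
\item $J$ be the {\upshape(}nilpotent{\upshape)} algebra generated by $\rho(\Gamma)-1$, and $Z$ be its center.
\end{itemize}
Then there exist inequivalent embeddings $\sigma_1,\ldots,\sigma_m$, $\sigma_i$-polynomial homomorphisms $P_i$ from $G$ to $(1+J)/(1+Z)$, and a bounded homomorphism $b$ from $\Gamma$ to $(1+J)/(1+Z)$, all commuting with one another, such that
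$$\rho(\gamma)\equiv b(\gamma)P_1(\gamma)\cdots P_m(\gamma)\pmod{1+Z}\qquad\text{for all $\gamma\in\Gamma$.}$$
\end{thm}

Theorem~\ref{arith}, Corollary~\ref{rigid} and Proposition~\ref{exotic} are proved in Section~\ref{RigidSect}, using a theorem whose proof occupies the rest of the paper. Theorem~\ref{super} is proved in Section~\ref{SuperSect}.

\begin{rem}
Our results are all modulo the center, and we do not describe the embedding of $Z(\Gamma)$ in $Z(G)$. Some such restriction is necessary. A lattice in $(F,+)$ is an $\F_p$-vector space of infinite dimension, so its homomorphisms are completely arbitrary (cf.\ \cite[\S1]{LW} and \cite{Studenmund}). Also, Corollary~\ref{rigid} is false if the centers are not factored out (see~\ref{center}). For the groups that they consider, Lifschitz and Witte extend automorphisms to the center as well.
\end{rem}

\begin{rem}
Lattices in unipotent groups occur as cusp subgroups of nonuniform lattices in rank-one groups \cite{RagCharp,Lubotzky}. Other rigidity and arithmeticity theorems in positive characteristic can be found in \cite{Venky,Lif1,Lif2}.

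The plan of deducing arithmeticity from superrigidity, by applying all automorphisms of a large field, is due to Margulis \cite[Ch.~IX]{Margulis}. The idea of combining commutators to produce an honest multiplication appears, for two-dimensional groups, in \cite[\S2]{LW}. We also adapt the proof of the Borel Density Theorem (in~\ref{indep}), Greenberg's use of truncated arcs \cite{Greenberg} (in~\ref{open}), and the work of Tits and Oesterl\'e on wound groups \cite[App.~B]{CGP}, \cite{Oesterle} (in~\ref{fg}).
\end{rem}

\section{Rigid lattices and non-arithmetic lattices}\label{RigidSect}

\begin{proof}[{\bf Proof of Theorem~\ref{arith} and Corollary~\ref{rigid}}]
Theorem~\ref{arith} is the case $G'=G$ of Theorem~\ref{joint} below.

For the corollary, use $\lambda$ to identify $\Gamma$ with~$\Gamma'$. Theorem~\ref{joint} provides open homomorphisms $\phi\colon G\to H$ and $\phi'\colon G'\to H$ that agree on~$\Gamma$, and whose kernels are the centers. The open subgroup $\phi(G)\cap\phi'(G')$ contains $\phi(\Gamma)$, which is cocompact in both $\phi(G)$ and $\phi'(G')$. So it has finite index in both, and $(\phi')^{-1}\phi$ is the desired virtual isomorphism.
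\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{exotic}}]
For $a\in F^\times$, let $L_a(x)=x+ax^p$, and let $G_a$ be $F^3$ with the product
$$(x,y,z)(x',y',z')=\bigl(x+x',\,y+y',\,z+z'+L_a(x)y'\bigr).$$
The map $(x,y,z)\mapsto(L_a(x),y,z)$ is an open, proper homomorphism to the Heisenberg group. Hence the inverse image $\Gamma_a$ of $(F^-)^3$ is a lattice. Let $\Lambda_a=L_a(F)\cap F^-$ and $K=\F_p(t)$. Modulo its center, a finite-index subgroup of~$\Gamma_a$ is a finite-index subgroup $M$ of $\Lambda_a\times F^-\subset K^2$, and the commutator is the determinant.

Suppose $\lambda$ is a virtual isomorphism from $\Gamma_a$ to~$\Gamma_{a'}$. It induces an isomorphism $M\to M'$ that preserves proportionality over~$K$. So, for $s=0$ or $s=1$, it takes the points of~$M$ on the line $y=sx$ onto the points of~$M'$ on a non-vertical line. Taking first coordinates, we obtain an isomorphism $f$ between finite-index subgroups of $\Lambda_a$ and~$\Lambda_{a'}$. Let $Y=\{\,y\mid(0,y)\in M\,\}$. Taking commutators, we obtain an additive injection $g\colon Y\to K$ such that $\lambda(xy)=f(x)g(y)$.

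Consider those $r\in K$ for which there is some $\tau(r)\in K$ with $g(ry)=\tau(r)g(y)$ for all $y$ in a finite-index subgroup of~$Y$. They form a subfield~$K'$, and $\tau$ is an embedding of $K'$ in~$K$. Fix a nonzero $x_0$ in the domain of~$f$. Since $x_0\cdot(x/x_0)y=xy$, we have $x/x_0\in K'$ and $f(x)=f(x_0)\tau(x/x_0)$. Therefore $\Lambda_{a'}$ is commensurable with $f(x_0)\,\tau(K'\cap x_0^{-1}\Lambda_a)$. For a given~$a$, there are only countably many groups of this form.

On the other hand, $\Lambda_{a'}$ is cocompact in $L_{a'}(F)$. So if $\Lambda$ is commensurable with $\Lambda_{a'}$, then the subgroups $t^{pn}\Lambda$ converge to $a'F^p$ as $n\to\infty$. There are $2^{\aleph_0}$ different subgroups $a'F^p$, and each virtual isomorphism class accounts for only countably many of them. Finally, there are only countably many commensurability classes of $S$-arithmetic groups.
\end{proof}

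\begin{rem}\label{center}
Let $\wp(z)=z^p-z$. Let $G$ be the product of the Heisenberg group with~$F$, and let $G'$ be $F^3$ with the cocycle $\wp(xy')$. The map $\wp$ is injective on $t^{-1}F^-$, and its image has infinite index in~$F^-$. Hence the lattices $(t^{-1}F^-)^3\times F^-$ in~$G$ and $(t^{-1}F^-)^2\times F^-$ in~$G'$ are isomorphic. However, $G$ is not virtually isomorphic to~$G'$. In every open subgroup of finite index in~$G'$, the commutator subgroup is open in the center, and this fails for~$G$.
\end{rem}

\section{Polynomials in Cartier coordinates}

\begin{notation}\ 
\begin{itemize}
\item $\cP$ is the ring of $F$-valued C-polynomials on $F^m$, and $\cP_\sigma$ is the ring of $\sigma$-polynomials. These are domains of countable dimension, over $F$ and~$\Omega$ respectively. The ring $\cP_\sigma$ is closed under $p$th roots, so it depends only on the equivalence class $[\sigma]$.
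\item A subset of $F^m$ is \emph{C-dense} if no nonzero C-polynomial vanishes on it. Nonempty open sets are C-dense.
\item A monomial is \emph{primitive} if it is not a $p$th power. (So $1$ is not primitive.)
\item We identify a split group $G$ with~$F^m$, with the identity at the origin, and we embed $G$ in some $\UT_n(F)$.
\item $G_k$ and $\Gamma_k$ are the terms of the lower central series of the abstract groups $G$ and~$\Gamma$.
\end{itemize}
C-polynomial maps are continuous, and are closed under composition. The Cartier coordinates of the elements of a finitely generated ring~$R$ lie in a finitely generated ring, because $R$ is a finite module over~$R^q$. A split group has finite exponent, so all representations of its subgroups in characteristic~$p$ are unipotent. Each of its bounded subsets lies in a compact, open subgroup.
\end{notation}

We use the following standard facts.
\begin{itemize}
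\item Homomorphic images of split unipotent groups are split \cite[Thm.~15.4]{Borel}.
\item The quotient map from a unipotent group to its quotient by a split normal subgroup has a regular section \cite[\S14.2]{Springer}.
\item A smooth, connected unipotent group has a largest split normal subgroup, whose formation commutes with separable extensions. Every morphism from an affine space to the quotient is constant \cite[B.3.2, B.3.4]{CGP}.
\end{itemize}

\begin{lem}\label{indep}
Let $\sigma_1,\ldots,\sigma_r$ be inequivalent embeddings of $F$ in~$\Omega$.
\begin{enumerate}
\item Multiplication embeds $\cP_{\sigma_1}\otimes\cdots\otimes\cP_{\sigma_r}$ in the ring of functions on~$F^m$. Every bounded function in the image is constant.
\item If $f_i$ is a $\sigma_i$-polynomial map from $F^m$ to a linear algebraic group, with $f_i(0)=1$, and $f_1\cdots f_r$ is bounded, then every $f_i$ is trivial.
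\item Let $\Gamma$ be a cocompact subgroup of a split group~$G$, and let $\cB$ be the algebra of bounded matrix coefficients of finite-dimensional representations of~$\Gamma$ over~$\Omega$. Then multiplication embeds $\cB\otimes\cP_{\sigma_1}\otimes\cdots\otimes\cP_{\sigma_r}$ in the ring of functions on~$\Gamma$. In particular, $\Gamma$ is C-dense.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $x_1,\ldots,x_M$ be the Cartier coordinates of some level. They range independently over~$F$. The additive functions $\sigma_i(x_j)^{p^k}$ are linearly independent, by Dedekind's Lemma. By Artin's Theorem \cite[Thm.~VI.12.1]{Lang}, an algebraic relation among additive functions implies an additive one. So the $\sigma_i(x_j)$ are algebraically independent. Thus distinct monomials in them are distinct characters of $(F^\times)^M$, and each monomial that occurs in a polynomial is a linear combination of dilates of that polynomial. Nonconstant monomials are unbounded.

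(2) The product is constant, by (1). The injectivity in (1) then gives $f_1(y_1)\cdots f_r(y_r)=1$ for all $y_1,\ldots,y_r$.

(3) Finitely many of the functions in question are coefficients of a bounded representation $b$ of~$\Gamma$ and of $\sigma_i$-polynomial representations $P_i$ of~$G$. Let $P=(P_1,\ldots,P_r)$, and let $\mathbf B$, $\mathbf T$ and $\mathbf X$ be the Zariski closures of $b(\Gamma)$, $P(G)$ and $(b,P)(\Gamma)$. By (1), $\mathbf T$ is the product of the closures of the $P_i(G)$. So we need to show that $\mathbf X=\mathbf B\times\mathbf T$.

Since $\mathbf X$ is unipotent, Chevalley's Theorem shows that it is the stabilizer, under left translation, of a set of regular functions $\Phi$ on $\mathbf B\times\mathbf T$. Write $G=\Gamma C$ with $C$ compact. For $\gamma,\delta\in\Gamma$ and $c\in C$, the value $\Phi\bigl(b(\delta),P(\gamma c)\bigr)=\Phi\bigl(b(\gamma^{-1}\delta),P(c)\bigr)$ is bounded. By (1), $\Phi$ does not depend on its second variable. Hence $\mathbf X\supset1\times\mathbf T$.
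\end{proof}

\begin{lem}\label{waring}
Let $e=(e_1,\ldots,e_r)\colon F^m\to F^r$, where the $e_k$ are distinct primitive monomials. Then there are polynomial maps $y_1,\ldots,y_N\colon F^r\to F^m$ such that $\sum_ie\bigl(y_i(v)\bigr)=v$ for all $v\in F^r$.
\end{lem}

\begin{proof}
The additive span $D$ of $e(F^m)$ is a subring of~$F^r$. No nontrivial linear combination of the~$e_k$ has differential zero, so $D$ is open, by the Implicit Function Theorem. Multiplying by powers of $e(t^{-1},\ldots,t^{-1})$, we see that $D=F^r$.

The maps $F\to F^r$ of the form $\sum_ie\bigl(y_i(z)\bigr)$, with polynomial~$y_i$, form a module over $D=F^r$. Some variable occurs in~$e_k$ with an exponent $d$ that is prime to~$p$. Set it equal to $z+a$, and set the other variables equal to~$1$. This shows that the module contains $(z+a)^d\varepsilon_k$ for all $a\in F$, where $\varepsilon_k$ is the $k$th basis vector. So it contains $dz\,\varepsilon_k$. Now add over~$k$, using a different variable~$z$ for each~$k$.
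\end{proof}

The next lemma puts no continuity or algebraicity assumption on~$\chi$.

\begin{lem}\label{char}
Let $c\colon F^m\to\UT_n(F)$ be C-polynomial, with $c(0)=1$, and let $\chi$ be a homomorphism from the group generated by $c(F^m)$ to an $\F_p$-vector space~$A$. Then, in the Cartier coordinates of any sufficiently high level,
$$\chi\bigl(c(x)\bigr)=\sum_kL_k\bigl(e_k(x)\bigr),$$
where the $e_k$ are finitely many distinct primitive monomials, and the $L_k\colon F\to A$ are additive. If $\chi$ is locally constant, then so are the~$L_k$.
\end{lem}

\begin{proof}
We may assume that $c$ is a polynomial map, of degree at most~$d$. Choose $q\ge n$, let $M=mq$, and define $c'$ on $F^M$ by $c'(x_0,\ldots,x_{q-1})=c\bigl(\sum t^kx_k\bigr)$. In the Cartier coordinates of level~$q$, the map $c$ is $c'(x^q)$.

Regard $F^M$ as a monoid under coordinatewise multiplication. The monomials of degree at most~$nd$ define a ring homomorphism $\varepsilon$ from $\F_p[F^M]$ to a power of~$F$. Let $a=[a_1]+\cdots+[a_s]$ be in its kernel. Suppose $h\colon F^M\to\UT_n(F)$ is a polynomial map whose entries on the $j$th superdiagonal have degree at most~$jd$, for each~$j$. Then $h(a_1x)\cdots h(a_sx)$ is a map of the same kind. If $h$ vanishes on the first $j-1$ superdiagonals, then this new map vanishes on the first~$j$.

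Applying this operation $q$ times to~$c'$ gives the trivial map. So $a^q=\sum[a_i^q]$ annihilates the function $\chi\circ c'$. Evaluating at $(1,\ldots,1)$, we obtain $\sum_i\chi\bigl(c'(a_i^q)\bigr)=0$. Therefore $\chi\bigl(c'(x^q)\bigr)$ is an additive function of $\varepsilon([x])$. Every nonconstant monomial is a $p^j$th power of a primitive one, so collecting terms gives the desired form. The last assertion follows from Lemma~\ref{waring}, which gives $\sum_kL_k(v_k)=\chi\bigl(\prod_ic(y_i(v))\bigr)$.
\end{proof}

\begin{cor}\label{twovar}
Let $c\colon F^m\times F^{m'}\to\UT_n(F)$ be C-polynomial, with $c(g,0)=1$ for all~$g$, and let $\chi$ be as in Lemma~\ref{char}.
\begin{enumerate}
\item We may write $\chi\bigl(c(g,y)\bigr)=\sum_{j,k}L_{jk}\bigl(u_j(g)\,e_k(y)\bigr)$, where the $u_j\in\cP$ are linearly independent, the $e_k$ are distinct primitive monomials in Cartier coordinates of~$y$, and the $L_{jk}$ are additive. They are locally constant if $\chi$ is.
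\item If $\Delta$ is C-dense in~$F^m$, then there are finitely many $\delta_i\in\Delta$ such that the elements $\chi\bigl(c(\delta_i,y)\bigr)$ generate the image of~$\chi$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Apply Lemma~\ref{char}. The terms that do not involve~$y$ add up to~$0$. Any other monomial has the form $u(g)e_k(y)^q=\sum_lt^l\bigl(u(g)_l\,e_k(y)\bigr)^q$, where the $u(g)_l$ are the Cartier coordinates of~$u(g)$. Express all of these coordinates in terms of a basis of their span.

(2) Choose the $\delta_i$ so that the matrix $\bigl(u_j(\delta_i)\bigr)$ is invertible, and work modulo the subgroup in question. Lemma~\ref{waring} gives $\sum_jL_{jk}\bigl(u_j(\delta_i)z_i\bigr)=0$ for all $i$, $k$ and $z_i\in F$. Adding over~$i$, we see that every $L_{jk}$ is~$0$.
\end{proof}

\begin{cor}\label{lcs}
Let $G$ be a split group.
\begin{enumerate}
\item If $\Gamma$ is a cocompact subgroup of~$G$, then there is a compact, open subgroup $U$ such that $G_k=\Gamma_k(U\cap G_k)$ for all $k\ge1$.
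\item If an open subgroup $G^0$ is the image of a C-polynomial map $\psi\colon F^m\to G$, with $\psi(0)=1$, then $[G^0,G^0]=[G,G]$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $k\ge2$. The abelian group $G_k/G_{k+1}$ has $p$-power exponent, so a set generates it if it does so modulo $p$th powers.

(1) Write $G=\Gamma C$ with $C$ compact. Apply \ref{twovar}(2) to $c=[g_1,\ldots,g_{k-1},y]$. We obtain finitely many $\delta_i\in\Gamma_{k-1}$ such that the sets $[\delta_i,G]$ generate $G_k/G_{k+1}$. Hence $G_k=\Gamma_kG_{k+1}U_k$, where $U_k$ is the bounded group generated by the sets $[\delta_i,C]$. Let $U$ contain $C$ and all of the~$U_k$, and use downward induction on~$k$.

(2) Work modulo $G^0_kG_{k+1}G_k^p$. Applying \ref{twovar}(2) to $[g_1,\ldots,g_{k-1},\psi(y)]$ shows that $k$-fold commutators vanish when their last entry is in~$G^0$. Applying it to $[y,g_2,\ldots,g_k]$ then shows that they all vanish. So $G_k=G^0_kG_{k+1}$, and downward induction gives $G_2=G_2^0$.
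\end{proof}

\begin{lem}\label{cover}
Let $G$ be a split group. For $i=1,\ldots,r$, let
\begin{itemize}
\item $\sigma_i$ be an embedding of $F$ in a field~$\Omega_i$,
\item $J_i$ be a finite-dimensional, nilpotent, associative $\Omega_i$-algebra, and
\item $P_i$ be a $\sigma_i$-polynomial homomorphism from $G$ to the quotient of $1+J_i$ by a split normal subgroup.
\end{itemize}
Then there are a split group $\tilde G$ and a C-polynomial homomorphism $\tilde G\to G$, with a C-polynomial section $s$ satisfying $s(1)=1$, such that each $P_i$ lifts to a $\sigma_i$-polynomial homomorphism $\theta_i\colon\tilde G\to1+J_i$.
\end{lem}

\begin{proof}
Replacing $\bG$ with $\bG^{[q]}$, we may assume that only ordinary polynomials occur. There are regular functions $u_k$ on~$G$, vanishing at~$1$, such that the embedding $G\subset\UT_n(F)$ is $1+\sum u_k(g)A_k$, with strictly upper triangular~$A_k$, and each $P_i$ lifts to a map $1+\sum\sigma_i\bigl(u_k(g)\bigr)A_{ik}$, with $A_{ik}\in J_i$.

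Let $s(g)=1+\sum u_k(g)X_k$, where the $X_k$ are the generators of a free nilpotent associative $F$-algebra of large class. Let $\tilde{\bG}$ be the Zariski closure of the group generated by $s(G)$. It is smooth and connected. It is split, because $s$ becomes constant modulo the largest split normal subgroup. The substitutions $X_k\mapsto A_k$ and $X_k\mapsto A_{ik}$ define the required homomorphisms. They are compatible with the~$P_i$ on $s(G)$, hence everywhere.
\end{proof}

\begin{lem}\label{open}
Let $\phi\colon G\to\UT_N(F)$ be a C-polynomial homomorphism from a split group, and let $\bH_q$ be the Zariski closure of $\phi(G)$ in $\UT_N^{[q]}$. For all large~$q$, the group $\bH_q$ is split, and $\phi\colon G\to\bH_q(F)$ is an open map.
\end{lem}

\begin{proof}
We may assume that $\phi$ is algebraic. Then $\bH_q$ is an image of $\bG^{[q]}$, so it is split. The kernel of~$\phi$ has a smooth subgroup $\mathbf N$ with the same points over every separable extension of~$F$ \cite[Lem.~C.4.1]{CGP}, and $\mathbf N$ is normal in~$\bG$. Let $\bA=\bG/\mathbf N$. The map $G\to\bA(F)$ is open, because it comes from a smooth morphism. The kernel $\mathbf K$ of the induced map $\psi\colon\bA\to\UT_N$ has no nontrivial points over any separable extension.

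The Taylor expansion $f(t)\mapsto f(t+\epsilon)$ makes $\bar F((\epsilon))$ a separable extension of~$F$, so $\mathbf K(\bar F[[\epsilon]])$ is trivial. The groups $\mathbf K(\bar F[\epsilon]/\epsilon^q)$ form an inverse system of algebraic groups, so they satisfy the Mittag-Leffler condition. Hence, for large~$q$, the image of $\mathbf K(\bar F[\epsilon]/\epsilon^q)$ in $\mathbf K(\bar F)$ is trivial.

Now $\bA^{[q]}(\bar F)=\bA(\bar F\otimes_{F^q}F)=\bA(\bar F[\epsilon]/\epsilon^q)$, and the natural map $\bA^{[q]}\to\bA$ is reduction modulo~$\epsilon$. So the coordinates of~$\bA$ are constant on the geometric fibers of $\bA^{[q]}\to\bH_q$. Therefore, some $p$-power of each of them is a regular function on~$\bH_q$. Extraction of $p$-power roots is given by a Cartier coordinate, so there is a C-polynomial map $r\colon\UT_N(F)\to\bA(F)$ with $r\psi=\id$.

Thus $\psi$ is a homeomorphism from $\bA(F)$ onto $\{\,u\mid\psi r(u)=u\,\}$. This set is defined by C-polynomials, so it contains $\bH_q(F)$ when $q$ is large. It is also contained in $\bH_q(F)$, because the image of~$G$ is C-dense in $\bA(F)$.
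\end{proof}

\section{Superrigidity}\label{SuperSect}

\begin{notation}\label{settings}
We treat two settings at the same time.
\begin{itemize}
\item[(V)] $\Omega$ is a valued field, as in Definition~\ref{sigmapoly}, and ``bounded'' has its usual meaning.
\item[(R)] $\Omega$ is any field of characteristic~$p$, and a set is called \emph{bounded} if it lies in a finitely generated subring. In this setting there are no embeddings~$\sigma$, so all sums and products indexed by them are empty.
\end{itemize}
Let $J$ be a finite-dimensional, nilpotent, associative $\Omega$-algebra with center~$Z$, and let $Q=(1+J)/(1+Z)$. In both settings, a bounded subset of $1+J$ or of~$Q$ generates a bounded subgroup. For $x,y\in Q$, the commutator $[x,y]$ is a well-defined element of $1+J$. We say that $x$ and~$y$ \emph{commute strongly} if it is trivial.
\end{notation}

\begin{defn}
Let $\rho\colon\Gamma\to Q$ be a homomorphism. For a formal product of commutators $w=\prod[\gamma_j,\delta_j]$, let $w(\rho)=\prod[\rho(\gamma_j),\rho(\delta_j)]\in1+J$. We call $\rho$ an \emph{admissible representation} if
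\begin{itemize}
\item $J$ is generated by the elements $x$ such that $1+x$ lifts an element of $\rho(\Gamma)$, and
\item $w(\rho)$ takes only finitely many values as $w$ ranges over the products that are trivial in~$\Gamma$.
\end{itemize}
A \emph{coordinate function} of~$\rho$ is the composite of~$\rho$ with a regular function on~$Q$.
\end{defn}

A linear representation gives an admissible one, so Theorem~\ref{super} is a special case of the following result.

\begin{thm}\label{super2}
Let $\Gamma$ be a lattice in a split group~$G$, and let $\rho\colon\Gamma\to Q$ be admissible. Then $\rho=bP_1\cdots P_m$ on~$\Gamma$, where
\begin{itemize}
\item $b\colon\Gamma\to Q$ is a bounded homomorphism,
\item the $P_i\colon G\to Q$ are $\sigma_i$-polynomial homomorphisms, for inequivalent~$\sigma_i$, and
\item the images of any two different factors commute strongly.
\end{itemize}
In setting {\upshape(R)}, this says that $\rho$ is bounded.
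\end{thm}

\begin{proof}
We use induction on $\dim J$. Choose a nonzero $\epsilon\in J$ with $J\epsilon=\epsilon J=0$. If two elements $x,y$ of $1+J$ commute modulo~$\epsilon$, define $\langle x,y\rangle\in\Omega$ by $xy-yx=\langle x,y\rangle\epsilon$. Then $[x,y]=1+\langle x,y\rangle\epsilon$. The same notation makes sense for elements of~$Q$.

Let $Z'\subset J$ be the inverse image of the center of $J/\Omega\epsilon$. We have $Z'Z'\subset Z$, so the central subgroup $V=(1+Z')/(1+Z)$ of~$Q$ is the vector space $Z'/Z$. Since $\rho$ is admissible, the functionals $\langle\,\cdot\,,\rho(\delta)\rangle$, for $\delta\in\Gamma$, span the dual of~$V$. By induction, we have a decomposition $\bar\rho=\bar b\bar P_1\cdots\bar P_m$ in $Q/V$.

\step{1}{We lift this decomposition, with an error term in~$V$.}
By Lemma~\ref{cover}, the $\bar P_i$ lift to homomorphisms $\theta_i\colon\tilde G\to1+J$. The inverse image $\tilde\Gamma$ of~$\Gamma$ is closed and cocompact in~$\tilde G$. Choose a bounded subgroup $B$ of~$Q$ that maps onto $\bar b(\Gamma)$. Then $\rho\cdot(\theta_1\cdots\theta_m)^{-1}$ is a homomorphism from $\tilde\Gamma$ to~$BV$. Compose it with the map $BV\to V/(V\cap B)$, and then with an $\F_p$-linear section, to obtain a homomorphism $z\colon\tilde\Gamma\to V$. We now have
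$$\rho=\theta_0\theta_1\cdots\theta_m\theta_{m+1}\quad\text{on }\tilde\Gamma,$$
where $\theta_0\colon\tilde\Gamma\to B$ is a homomorphism and $\theta_{m+1}=z$. Lifts of different factors commute modulo~$\epsilon$. All of the factors are bounded on compact sets.

\step{2}{The error term defines a bilinear form.}
Let $\beta(\gamma,\delta)$ be the sum of $\langle\theta_i(\gamma),\theta_j(\delta)\rangle$ over all pairs $(i,j)$ with $i\neq j$ or $i=j=m+1$. This function is antisymmetric, and is a homomorphism in each variable. It has finite rank, because $xy-yx$ is bilinear in $x$ and~$y$. For a product $w=\prod[\gamma_j,\delta_j]$ in~$\tilde\Gamma$, we have
$$w(\rho)=w(\theta_0)\,\theta_1(w)\cdots\theta_m(w)\,\Bigl(1+\sum_j\beta(\gamma_j,\delta_j)\,\epsilon\Bigr).$$
If the value of~$w$ stays in a compact subset of~$\tilde G$, then its image in~$\Gamma$ stays in a finite set, so $w(\rho)$ does too. Then $\sum\beta(\gamma_j,\delta_j)$ is bounded. Thus Proposition~\ref{bilinear} below applies to~$\beta$. We use its notation $\cE_0$, $\cE_\sigma$ and~$\cE$.

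\step{3}{We may assume that $z$ is trivial and that the factors are defined on $\Gamma$ and~$G$.}
For fixed~$\delta$, Proposition~\ref{bilinear} shows that $\beta(\,\cdot\,,\delta)\in\cE$. The terms with $i\le m$ clearly belong to~$\cE$, and the remaining terms add up to $\langle z(\cdot),\rho(\delta)\rangle$. Therefore $z$ is the product of a bounded homomorphism and finitely many $\sigma$-polynomial homomorphisms $\tilde G\to V$. Absorb these into the other factors, adding new embeddings~$\sigma_i$ if necessary. Then $\rho=bP_1\cdots P_m$ on~$\tilde\Gamma$, with $b$ bounded and $P_i\colon\tilde G\to Q$ a $\sigma_i$-polynomial homomorphism.

The kernel of $\tilde G\to G$ is contained in~$\tilde\Gamma$, and $P_1\cdots P_m=b^{-1}$ is bounded on it. This kernel is the image of the C-polynomial map $g\mapsto g\,s(\bar g)^{-1}$, where $\bar g$ is the image of~$g$ in~$G$. So each $P_i$ is trivial on it, by \ref{indep}(2). Hence the $P_i$ descend to~$G$, and $b$ descends to~$\Gamma$.

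\step{4}{The factors commute strongly.}
Lift the new $P_i$ to homomorphisms $\theta_i$ on a new cover, let $\theta_0=b$, and repeat Step~2 with $z$ trivial. The term $\langle\theta_i(\cdot),\theta_j(\cdot)\rangle$ of~$\beta$ lies in $\cE_{\sigma_i}\otimes\cE_{\sigma_j}$, where $\cE_{\sigma_0}$ means~$\cE_0$. Proposition~\ref{bilinear} shows that it vanishes for $i\ne j$. By \ref{indep}(3), the vanishing extends from $\Gamma$ to~$G$ in each polynomial factor.
\end{proof}

\subsection*{Using commutative algebra to analyze the bilinear form}
It remains to prove the proposition that was used in Steps 3 and~4.

\begin{notation}
Let $\Gamma$ be a closed, cocompact subgroup of a split group~$G$.
\begin{itemize}
\item $\cE_0$ is the space of bounded homomorphisms $\Gamma\to\Omega$.
\item $\cE_\sigma$ is the space of $\sigma$-polynomial homomorphisms $G\to\Omega$, restricted to~$\Gamma$.
\item $\cE=\cE_0\oplus\bigoplus_{[\sigma]}\cE_\sigma$. The sum is direct by \ref{indep}(3).
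\item $D$ is the space of additive maps $F\to\Omega$ that are bounded on compact sets, modulo the bounded ones. It is a module over the domain $\Omega\otimes_{\F_p}F$, by $\bigl((c\otimes a)L\bigr)(z)=c\,L(az)$.
\item $D_\sigma$ is the submodule of additive $\sigma$-polynomials. The direct sum of the $D_\sigma$ embeds in~$D$, by \ref{indep}(1).
\end{itemize}
\end{notation}

\begin{lem}\label{torsion}
Every torsion element of~$D$ lies in $\bigoplus D_\sigma$. In setting {\upshape(R)}, this says that $D$ is torsion free.
\end{lem}

\begin{proof}
Represent the element by a map $L$ that vanishes on $t\F_p[[t]]$, and let $\hat L=\sum_{n\ge0}L(t^{-n})X^n$. Embed $\Omega\otimes F$ in $\Omega((X))$ by $t\mapsto X$. The module structure becomes multiplication of series. So there is a nonzero $h\in\Omega\otimes F$ such that $h\hat L$ has bounded coefficients. The coefficients of~$h$ take only finitely many values.

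In setting (R), the coefficients of $h^{-1}$ are therefore bounded, so $L$ is bounded.

In setting (V), we may normalize $h$ to be a power series with $h(0)\ne0$ whose largest coefficient has absolute value~$1$. By Weierstrass preparation and division, $\hat L$ is the sum of a series with bounded coefficients and a linear combination of series $(1-X/\zeta)^{-k-1}$, with $0<|\zeta|<1$. The $n$th coefficient of the latter series is $\binom{n+k}{k}\zeta^{-n}$. Modulo~$p$, the binomial coefficient is periodic in~$n$, with period any $q>k$. Let $\sigma$ be the continuous embedding with $\sigma(t)=\zeta$. For suitable constants~$c_j$, the additive $\sigma$-polynomial $z\mapsto\sum_jc_j\,\sigma(t^jz_j^q)$ takes the value $\binom{n+k}{k}\zeta^{-n}$ at~$t^{-n}$, for all $n\ge0$.
\end{proof}

\begin{prop}\label{bilinear}
Let $\beta=\sum_if_i\otimes g_i$ be an antisymmetric function on $\Gamma\times\Gamma$, where the $f_i$ and $g_i$ are finitely many homomorphisms $\Gamma\to\Omega$ that are bounded on compact sets. Assume that, for each compact $C\subset G$, the set
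\begin{equation}\label{tame}
\Bigl\{\,\sum_j\beta(\gamma_j,\delta_j)\Bigm|\prod_j[\gamma_j,\delta_j]\in C\,\Bigr\}
\end{equation}
is bounded. Then $\beta\in(\cE_0\otimes\cE_0)\oplus\bigoplus_{[\sigma]}(\cE_\sigma\otimes\cE_\sigma)$.
\end{prop}

\begin{proof}
We may assume that the $f_i$ are linearly independent.

\step{1}{We convert the hypothesis into linear equations in~$D$.}
Choose $U$ as in \ref{lcs}(1). Let $\mathfrak b$ be a bounded additive subgroup of~$\Omega$ that contains each $g_i(\Gamma\cap U)$ and the set \eqref{tame} for $C=U$. There is a homomorphism $\xi\colon\Gamma_2\to\Omega/\mathfrak b$ with $\xi[\gamma,\delta]=\beta(\gamma,\delta)$, and it is trivial on $\Gamma_3(\Gamma_2\cap U)$. By \ref{lcs}(1), we have
$$G/G_2U=\Gamma/\Gamma_2(\Gamma\cap U)\quad\text{and}\quad G_2/G_3(U\cap G_2)=\Gamma_2/\Gamma_3(\Gamma_2\cap U).$$
So, modulo~$\mathfrak b$, the $g_i$ extend to~$G$, and $\xi$ extends to~$G_2$. Compose with an additive section of $\Omega\to\Omega/\mathfrak b$. We obtain locally constant homomorphisms $\tilde g_i\colon G\to\Omega$ and $\tilde\xi\colon G_2/G_3\to\Omega$.

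Fix $\gamma\in\Gamma$. The set $\tilde\xi[\gamma,U]$ is finite and $G=\Gamma U$, so $\tilde\xi[\gamma,y]-\sum_if_i(\gamma)\tilde g_i(y)$ is a bounded function of $y\in G$. By \ref{char} and \ref{twovar}(1), we may write
$$\tilde\xi[g,y]=\sum_{j,k}L_{jk}\bigl(u_j(g)e_k(y)\bigr)\quad\text{and}\quad\tilde g_i(y)=\sum_kM_{ik}\bigl(e_k(y)\bigr).$$
Lemma~\ref{waring} allows us to separate the monomials~$e_k$. Thus, for all $k$ and all $\gamma\in\Gamma$,
\begin{equation}\label{linear}
\sum_j\bigl(1\otimes u_j(\gamma)\bigr)L_{jk}=\sum_i\bigl(f_i(\gamma)\otimes1\bigr)M_{ik}\quad\text{in }D.
\end{equation}

\step{2}{All of the $M_{ik}$ and $L_{jk}$ are torsion.}
Let $\ell$ be any homomorphism from the submodule that they generate to $\Omega\otimes F$. Apply $\ell$ to \eqref{linear}. As $\gamma$ varies, the left side stays in $\Omega_0\otimes F$, and the right side stays in $\Omega\otimes F_0$, for some finite subgroups $\Omega_0\subset\Omega$ and $F_0\subset F$. So both sides stay in the finite set $\Omega_0\otimes F_0$.

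A C-polynomial that takes only finitely many values on~$\Gamma$ is constant, because $\cP$ is a domain and $\Gamma$ is C-dense. So both sides are constant. They are~$0$, since the right side is a homomorphism. The $f_i$ are linearly independent, and so are the restrictions of the $u_j$ to~$\Gamma$. Hence $\ell(M_{ik})=\ell(L_{jk})=0$. A finitely generated module over a domain is torsion if it has no nonzero homomorphism to the domain.

\step{3}{Completion of the proof.}
By Lemma~\ref{torsion}, we have $M_{ik}=\sum_\sigma M_{ik}^\sigma$ and $L_{jk}=\sum_\sigma L_{jk}^\sigma$ in~$D$, with components in~$D_\sigma$. Let $g_i^\sigma(y)=\sum_kM^\sigma_{ik}\bigl(e_k(y)\bigr)$. Then $\tilde g_i-\sum_\sigma g_i^\sigma$ is bounded. Apply \ref{indep}(2) to the functions $g_i^\sigma(yy')-g_i^\sigma(y)-g_i^\sigma(y')$ to see that each $g_i^\sigma$ is a homomorphism. So $g_i\in\cE$. By antisymmetry, $\beta\in\cE\otimes\cE$.

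The $\sigma$-component of \eqref{linear} is an identity between $\sigma$-polynomials. It gives
$$\sum_if_i(\gamma)g_i^\sigma(y)=\sum_{j,k}L^\sigma_{jk}\bigl(u_j(\gamma)e_k(y)\bigr),$$
and the right side is a $\sigma$-polynomial in~$\gamma$. Therefore, the component of~$\beta$ in $\cE\otimes\cE_\sigma$ lies in $\cE_\sigma\otimes\cE_\sigma$. By antisymmetry, the component in $\cE_\sigma\otimes\cE_0$ also vanishes.
\end{proof}

\section{The factors of an admissible representation}

We wish to apply Theorem~\ref{super2} again to each factor, using a different absolute value. For this, we need to know that the factors are admissible.

Throughout this section, we are in setting~(V), and $\rho=bP_1\cdots P_m$ is a decomposition as in Theorem~\ref{super2}. The lifts of any one factor generate a subalgebra of~$J$. Its center is~$Z$, because it commutes with the other factors. We regard the factor as a representation in this subalgebra.

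\begin{prop}\label{factors}\ 
\begin{enumerate}
\item The Zariski closure of $\rho(\Gamma)$ is the direct product, as an abstract group, of the Zariski closures of the images of the factors. Each coordinate function of a factor has a $p$-power that is a coordinate function of~$\rho$.
\item Each $P_i$ is trivial on $Z(G)$.
\item The factors $b$ and $P_i|_\Gamma$ are admissible.
\end{enumerate}
\end{prop}

The proof of (3) requires two finiteness lemmas. A valuation of a finitely generated field is \emph{divisorial} if it comes from a prime divisor on a normal model.

\begin{lem}\label{fg}
Let $R$ be a finitely generated subring of a field of characteristic~$p$.
\begin{enumerate}
\item A subset of~$R$ that is bounded for every divisorial valuation of the fraction field of~$R$ is finite.
\item If $c_1,\ldots,c_n$ are linearly independent over a subfield~$k$, then the coefficients $a_i\in k$ of the elements $\sum a_ic_i$ of~$R$ lie in a finitely generated subring of~$k$.
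\item For each additive polynomial $L\colon F^r\to F$, there is an additive polynomial map $M\colon F^{r'}\to\ker L$, such that $M(R^{r'})$ has finite index in $R^r\cap\ker L$ for all sufficiently large finitely generated $R\subset F$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On a normal projective model, the elements of~$R$ have poles along only finitely many divisors. So the subset lies in the space of sections of a single divisor, which is finite.

(2) By Krull's Intersection Theorem, the $c_i$ remain independent modulo a high power of a maximal ideal of $k[R,c_1,\ldots,c_n]$. The quotient is a finite-dimensional $k$-algebra. In its regular representation, the matrix entries of the elements of~$R$ lie in a finitely generated ring. The $a_i$ are fixed linear functions of these entries.

(3) Let $L_0=\sum c_ix_i^{q_i}$ be the sum of the leading terms of~$L$ in the variables that occur. Suppose $L_0$ has a nontrivial zero $(a_i)$. Choose $l$ with $a_l\neq0$ and $q_l$ maximal. Replacing $x_l$ with $a_lx_l$, and $x_i$ with $x_i+a_ix_l^{q_l/q_i}$ for $i\neq l$, lowers the degree in~$x_l$ and does not change the other degrees. So, after an additive polynomial automorphism of~$F^r$, we may assume that $L$ involves only $x_1,\ldots,x_s$, and that $L_0$ has no nontrivial zero in~$F^s$. Let $M$ be the inclusion of the remaining coordinates.

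Let $K$ be the fraction field of~$R$, which we assume contains all of the coefficients, and let $q=\max q_i$. The $K^q$-subspaces $c_iK^{q_i}$ are independent, so there are $K^q$-linear maps $K\to K$ that take $L_0(x)$ to $c_ix_i^{q_i}$, for all $x\in K^s$. These are bounded operators for any divisorial valuation, because the valuation ring is a finite module over its ring of $q$th powers. Hence $\max|c_ix_i^{q_i}|\le C\,|L_0(x)|$ on~$K^s$. It follows that the zeros of~$L$ in~$K^s$ are bounded. By~(1), only finitely many of them are in~$R^s$.
\end{proof}

\begin{lem}\label{relations}
Let
\begin{itemize}
\item $c$ be a C-polynomial map from $F^m$ to a split group~$A$, with $c(0)=1$,
\item $N$ be the group generated by $c(F^m)$,
\item $\psi\colon A\to\UT_n(F)$ be a C-polynomial homomorphism, and
\item $N^0$ be the normal subgroup of~$N$ that consists of the values of all C-polynomial maps $F^k\to N\cap\ker\psi$ with $0\mapsto1$.
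\end{itemize}
Then, for every finitely generated ring $R\subset F$, the group $\langle c(R^m)\rangle\cap\ker\psi$ has finite image in $N/N^0$.
\end{lem}

\begin{proof}
Order the entries above the diagonal, one superdiagonal after another. If $\psi$ is trivial on~$N$, then $N^0=N$. Otherwise, let $\chi$ be the first entry of~$\psi$ that does not vanish on~$N$. It is a homomorphism $N\to F$. We use downward induction on its position.

Pass to Cartier coordinates, enlarging~$R$. Then $\chi\circ c=L\circ e$, where $e\colon F^m\to F^r$ is a list of distinct primitive monomials and $L$ is an additive polynomial. Lemma~\ref{waring} provides a polynomial map $s\colon F^r\to N$ with $s(0)=1$ and $\chi\circ s=L$. Choose $M$ as in \ref{fg}(3), enlarging $R$ again, and define
$$c'(v,x,y)=s(v)\,c(x)\,s\bigl(v+e(x)\bigr)^{-1}s\bigl(M(y)\bigr)\in N\cap\ker\chi.$$

For $x_1,\ldots,x_k\in R^m$, let $v_i=e(x_1)+\cdots+e(x_i)$. Then
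$$c(x_1)\cdots c(x_k)=c'(0,x_1,0)\,c'(v_1,x_2,0)\cdots c'(v_{k-1},x_k,0)\,s(v_k).$$
The pairs $\bigl(c(x_1)\cdots c(x_k),v_k\bigr)$ form a group. Those whose first entry is in $\ker\chi$ have $v_k\in R^r\cap\ker L$. On a subgroup of finite index in these, we have $v_k=M(y)$ with $y\in R^{r'}$, so $s(v_k)=c'(0,0,y)$. Thus a finite-index subgroup of $\langle c(R^m)\rangle\cap\ker\chi$ lies in the group generated by the values of~$c'$ at points with coordinates in~$R$. Apply the induction hypothesis to~$c'$.
\end{proof}

\begin{notation}\label{iota}
Let $J_G$ be the $F$-algebra generated by $G-1$, where $G\subset\UT_n(F)$, and let $\iota$ be the natural map from $G$ to the quotient of $1+J_G$ by its center. The kernel of~$\iota$ is $Z(G)$. Since $\Gamma$ is C-dense, $\iota|_\Gamma$ is admissible.
\end{notation}

\begin{proof}[{\bf Proof of Proposition~\ref{factors}}]
By \ref{indep}(3), the Zariski closure of $(b,P_1,\ldots,P_m)(\Gamma)$ is the product of the closures of the factors. Multiplication maps it onto the closure of $\rho(\Gamma)$. This homomorphism is injective: if a product is trivial, then each of its terms commutes strongly with all of the factors, so it is trivial. A bijective homomorphism of algebraic groups is finite and purely inseparable. This proves~(1).

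\step{1}{Each $P_i$ respects polynomial families of relations.}
Let $X$ be the subgroup of $G\times(1+J)^m$ generated by the elements
$$\bigl([g,h],[P_1(g),P_1(h)],\ldots,[P_m(g),P_m(h)]\bigr),\qquad g,h\in G.$$
We claim that the products $x_1\cdots x_m$, for $(1,x_1,\ldots,x_m)\in X$, form a bounded set.

Lift the $P_i$ to homomorphisms $\theta_i$ on a cover~$\tilde G$, so that $X$ is the image of~$\tilde G_2$. By \ref{lcs}(1), an element of $\tilde G_2$ that lies over~$1$ has the form $wu$, where $w$ is a product of commutators in~$\tilde\Gamma$, and $u$ is in a fixed compact set. The image of~$w$ in~$\Gamma$ stays in a finite set. So $\theta_1(w)\cdots\theta_m(w)=w(b)^{-1}w(\rho)$ is bounded. This proves the claim. By \ref{indep}(2), we conclude:
\begin{equation}\label{families}
\parbox{0.8\textwidth}{If $\bigl(1,x_1(y),\ldots,x_m(y)\bigr)\in X$ for all $y\in F^k$, where $x_i$ is $\sigma_i$-polynomial and $x_i(0)=1$, then each $x_i$ is trivial.}
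\end{equation}
For $z\in Z(G)$, apply this to $x_i(y)=[P_i(z),P_i(y)]$. We see that $P_i(z)$ commutes strongly with every factor, so it is trivial. This proves~(2).

\step{2}{We pass to a group in which $\Gamma$ has coordinates in a finitely generated ring.}
Let $\mathcal F$ be the algebra of C-polynomials on~$G$ whose values on~$\Gamma$ lie in a finitely generated subring of~$F$. By setting (R) of Theorem~\ref{super2}, the coordinate functions of~$\iota$ belong to~$\mathcal F$. For the same reason, each coordinate function of~$\rho$ takes its values in a finitely generated ring. By~(1), so do those of $P_i|_\Gamma$. By \ref{fg}(2), the coordinate functions of~$P_i$ are therefore in the span of $\sigma_i(\mathcal F)$.

The algebra $\mathcal F$ is invariant under translation by~$\Gamma$, and $\Gamma$ is C-dense. Hence $\iota$ and the $P_i$ can be expressed in terms of the entries of a single C-polynomial homomorphism $\phi\colon G\to\UT_N(F)$, all of whose entries are in~$\mathcal F$. By Lemma~\ref{open}, $\phi(G)$ is open in a split group $A=\bH_q(F)\cong F^d$. The coordinates of~$A$ are C-polynomials in the matrix entries, so $\phi(\Gamma)\subset R^d$ for some finitely generated ring~$R$. The expressions for $\iota$ and $P_i$ define maps on all of~$A$. They are homomorphisms, because $\phi(G)$ is C-dense.

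\step{3}{Completion of the proof.}
By Lemma~\ref{cover}, there is a cover $\tilde A\to A$, with section~$s$, on which $\iota$ and $P_i$ lift to homomorphisms $\psi\colon\tilde A\to1+J_G$ and $\theta_i\colon\tilde A\to1+J$. The inverse image of $\phi(G)$ in~$\tilde A$ is open, and it is the image of the C-polynomial map $(g,a)\mapsto s\bigl(\phi(g)\bigr)s(\bar a)^{-1}a$. By \ref{lcs}(2), its commutator subgroup is~$\tilde A_2$. Therefore $(\psi,\theta_1,\ldots,\theta_m)$ maps $\tilde A_2$ onto~$X$.

Apply Lemma~\ref{relations} to $\psi$ and $c(a,a')=[s(a),s(a')]$. By \eqref{families}, each $\theta_i$ is trivial on~$N^0$. If $w=\prod[\gamma_j,\delta_j]$ is trivial in~$\Gamma$, then $\prod c\bigl(\phi(\gamma_j),\phi(\delta_j)\bigr)$ belongs to $\langle c(R^{2d})\rangle\cap\ker\psi$, and its image under $\theta_i$ is $w(P_i)$. So $w(P_i)$ takes only finitely many values. Since $w(\rho)=w(b)\prod w(P_i)$, the same is true of $w(b)$.
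\end{proof}

\section{Construction of the global fields}

\begin{thm}\label{joint}
Suppose $\Gamma$ is a lattice in each of two split groups $G$ and~$G'$. Then the conclusion of Theorem~\ref{arith} holds for $G$ and for~$G'$, with the same $K_i$, $S_i$ and~$\bH_i$, and with homomorphisms $\phi$ and~$\phi'$ that agree on~$\Gamma$. {\upshape(}The two embeddings of $F$ in $K_{i,v}$ may be different.{\upshape)}
\end{thm}

Here is an outline of the proof. We first break each admissible representation into ``pure'' factors, which cannot be broken further by using any absolute value. The behavior of a pure factor under all absolute values is recorded by its type. The stabilizer of a type in the automorphism group of a large field determines a global field (see~\ref{field}). Factors of different types are independent, and this implies that $\phi$ is open.

\begin{notation}
Let $\kappa$ be an algebraically closed field of characteristic~$p$ with cardinality greater than $2^{\aleph_0}$, and let $\Omega\supset F$ be the completion of an algebraic closure of $\kappa((t))$.
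\begin{itemize}
\item Automorphisms of~$\Omega$ are not assumed to be continuous. They act on functions $\Gamma\to\Omega$, and on admissible representations.
\item The subfields that we consider have cardinality at most $2^{\aleph_0}$, so their embeddings in~$\Omega$ extend to automorphisms. Every divisorial valuation of a finitely generated field is induced by some embedding in~$\Omega$.
\item A bar denotes algebraic closure in~$\Omega$, and \emph{free} means algebraically independent. Over an algebraically closed field, free extensions are linearly disjoint.
\item $\cP_\sigma$ and $\cP'_\sigma$ are the rings of $\sigma$-polynomials on $G$ and on~$G'$, regarded as functions on~$\Gamma$.
\end{itemize}
\end{notation}

\begin{defn}
An admissible representation $\pi$ with infinite image is \emph{pure} if, for each $\alpha\in\Aut\Omega$, the coordinate functions of $\alpha\pi$ either all lie in~$\cB$, or all lie in a single ring $\cP_\sigma\cap\cP'_{\sigma'}$. Put $\tau(\alpha)=0$ in the first case, and $\tau(\alpha)=([\sigma],[\sigma'])$ in the second. The function $\tau$ is well defined, by \ref{indep}(3). We call it the \emph{type} of~$\pi$. The type of $\beta\pi$ is $(\beta\tau)(\alpha)=\tau(\alpha\beta)$.

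For such a type~$\tau$, let $\cA_\tau$ be the algebra of all matrix coefficients $f$ of~$\Gamma$ such that
\begin{itemize}
\item the values of~$f$ lie in a finitely generated ring, and
\item for every~$\alpha$, the function $\alpha f$ lies in $\cB$ or in $\cP_\sigma\cap\cP'_{\sigma'}$, as specified by $\tau(\alpha)$.
\end{itemize}
\end{defn}

\begin{lem}\label{pure}\ 
\begin{enumerate}
\item Every admissible representation $\rho$ is a product of finitely many pure representations and a representation with finite image. Each coordinate function of each factor has a $p$-power that is a coordinate function of~$\rho$.
\item The algebra $\cA_\tau$ contains the coordinate functions of all pure representations of type~$\tau$, and has countable dimension. Its nonconstant elements take infinitely many values.
\item If $\tau_1,\ldots,\tau_r$ are distinct, then multiplication is injective on $\cA_{\tau_1}\otimes\cdots\otimes\cA_{\tau_r}$.
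\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $\rho$ has infinite image and is not pure. Then, for some~$\alpha$, the decomposition of $\alpha\rho$ with respect to $G$ or~$G'$ has at least two nontrivial factors. By Proposition~\ref{factors}, the factors are admissible and have smaller Zariski closures. Apply $\alpha^{-1}$, and use Noetherian induction.

(2) The first assertion follows from setting (R) of Theorem~\ref{super2}. Then \ref{fg}(1) shows that $\tau(\alpha)\neq0$ for some~$\alpha$, so $\alpha\cA_\tau$ is contained in some~$\cP_\sigma$. This ring has countable dimension, and its nonconstant elements are unbounded on~$\Gamma$.

(3) If $r>1$, choose $\alpha$, and one of the groups $G$ and~$G'$, so that the corresponding components of the $\tau_i(\alpha)$ are not all equal. Group the indices according to this component. Apply \ref{indep}(3), and use induction within each group.
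\end{proof}

A nonconstant $f\in\cA_\tau$ determines~$\tau$, since $\tau(\alpha)$ can be read off from~$\alpha f$. So if $f$ takes its values in a field~$E$, then $\tau(\alpha)$ depends only on the embedding $j=\alpha|_E$, and we may write it as $\tau(j)$.

\begin{prop}\label{field}
For each type~$\tau$, there are a global field $K\subset\Omega$ and a finite, nonempty set $S$ of places of~$K$, with the following properties.
\begin{enumerate}
\item $\alpha\tau=\tau$ if and only if $\alpha$ agrees on~$K$ with an integer power of~$\Fr$.
\item The $\Aut(\Omega/K)$-conjugates of any $f\in\cA_\tau$ span a finite-dimensional space, which has a basis of functions with values in some $K^{1/q}$.
\item Each $K$-valued $f\in\cA_\tau$ takes its values in a finitely generated subring of~$K$, and is bounded at every place outside~$S$.
\item For each $v\in S$, there is a continuous embedding $\sigma_v\colon F\to K_v$, making $K_v$ a finite separable extension of~$F$, such that each $K$-valued $f\in\cA_\tau$ extends to a C-polynomial map $G\to K_v$. The same is true for~$G'$.
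\item The embeddings $j\colon K\to\Omega$ for which the first component of $\tau(j)$ is $[\id]$ are, up to powers of~$\Fr$, the restrictions of the $F$-embeddings $K_v\to\Omega$, for $v\in S$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\fG$ be the stabilizer of~$\tau$. It preserves $\cA_\tau$ and contains~$\Fr$. Fix a nonconstant $f_0\in\cA_\tau$, and let $E$ be the fraction field of a finitely generated ring that contains its values. Then $\fG\supset\Aut(\Omega/E)$. Let $d=\trdeg E$.

\step{1}{Suppose $E_1$ and $E_2$ are algebraically closed fields that are free over a common algebraically closed subfield~$E_0$. If $\fG$ contains $\Aut(\Omega/E_1)$ and $\Aut(\Omega/E_2)$, then it contains $\Aut(\Omega/E_0)$, and $E_0\neq\bar\F_p$.}
(The first assertion is a familiar fact about automorphism groups of fields.) Let $\alpha\in\Aut(\Omega/E_0)$. Choose $\beta\in\Aut(\Omega/E_1)$ so that $\beta E_2$ is free from $E_1\cdot\alpha E_1$ over~$E_0$. There is an automorphism $\alpha'$ that fixes $\beta E_2$ pointwise and agrees with $\alpha$ on~$E_1$. Both $\alpha'$ and $\alpha^{-1}\alpha'$ are in~$\fG$, so $\alpha\in\fG$.

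Now choose $\alpha$ with $\tau(\alpha)\ne0$. There is an automorphism $\alpha'$ that agrees with $\alpha$ on $\bar\F_p$ and maps $E$ into~$\kappa$, so that $\tau(\alpha')=0$. Hence $\fG$ does not contain $\Aut(\Omega/\bar\F_p)$.

\step{2}{There is an algebraically closed field~$E_0$ of transcendence degree~$1$ that is stable under~$\fG$, such that $\fG\supset\Aut(\Omega/E_0)$. If $f_0\in\cP_\sigma$ or $f_0\in\cP'_\sigma$, then $E_0\subset\overline{\sigma(F)}$.}
Suppose $f_0\in\cP_\sigma$, and let $L=\overline{\sigma(F)}$. Choose uncountably many $\alpha_\nu\in\Aut(\Omega/L)$ such that the fields $\alpha_\nu E$ are mutually free over~$L$. The functions $\alpha_\nu f_0$ all lie in~$\cP_\sigma$, which has countable dimension. By \ref{pure}(3), two of the types $\alpha_\nu\tau$ must be equal. Thus
\begin{equation}\label{move}
\text{there is some $\alpha\in\fG\cap\Aut(\Omega/L)$ such that $E'=\alpha E$ is free from $E$ over~$L$.}
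\end{equation}

By \ref{fg}(1), after replacing $\tau$ with a conjugate, we may assume that $\Omega$ induces a divisorial valuation on~$E$ for which $f_0$ is unbounded. Then $f_0$ does lie in some~$\cP_\sigma$. The residue field of~$E$ has transcendence degree $d-1$, and that of~$L$ is $\bar\F_p$. Therefore
$$\trdeg(EE'/E)\ge\trdeg(LEE'/LE)=\trdeg(LE'/L)\ge d-1.$$
By Step~1, $E$ and $E'$ are not free over~$\F_p$, so equality holds throughout.

Consequently, the locus over $\overline{LE}$ of a generating tuple of~$E'$ is defined over both $\bar E$ and~$L$. So it is defined over $E_0=\bar E\cap L$, and $\trdeg(E_0E'/E_0)=d-1$. Since $\alpha$ fixes~$E_0$, we have $E_0\subset\overline{E'}$. Hence $\trdeg E_0=1$, and $\bar E$ and $\overline{E'}$ are free over~$E_0$. By Step~1, $\fG\supset\Aut(\Omega/E_0)$.

Two distinct algebraically closed fields of transcendence degree~$1$ are free over~$\bar\F_p$. So Step~1 also shows that $E_0$ is stable under~$\fG$.

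Finally, return to any conjugate of~$\tau$ for which $f_0\in\cP_\sigma$. The automorphism $\alpha$ in \eqref{move} preserves $E_0\subset\bar E$, so $E_0$ is free from itself over~$L$. This means that $E_0\subset L$. The same argument applies to~$\cP'_\sigma$.

\medskip
Call a global field $K\subset E_0$ \emph{large} if $\fG\supset\Aut(\Omega/K)$. Large fields exist: take any $K$ over which the locus over~$E_0$ of a generating tuple of~$E$ is defined. An automorphism that fixes this~$K$ agrees on~$E$ with one that fixes~$E_0$.

\step{3}{Property {\upshape(2)} holds for every large~$K$.}
Choose uncountably many $\Aut(\Omega/E_0)$-conjugates of~$f$ whose fields of values are mutually free over~$E_0$. By \ref{pure}(2), one of them is a linear combination of others. By linear disjointness, its values span a finite-dimensional space over~$E_0$, so the values of~$f$ do too. Hence the $\Aut(\Omega/E_0)$-conjugates of~$f$ span a finite-dimensional space.

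The $\Aut(\Omega/K)$-conjugates form only finitely many orbits under $\Aut(\Omega/E_0)$, because the values of~$f$ lie in a finitely generated field. So their span is also finite dimensional. It has a basis that is dual to evaluation at suitable points of~$\Gamma$. This basis is fixed by $\Aut(\Omega/K)$, so its values are purely inseparable over~$K$. They lie in a finitely generated field, hence in some~$K^{1/q}$.

\step{4}{Properties {\upshape(3)}, {\upshape(4)} and {\upshape(5)} hold for every large~$K$, with a suitable~$S$.}
The first half of (3) follows from \ref{fg}(2). By Step~3, there is a nonconstant $K$-valued $f\in\cA_\tau$. Let $S$ be the set of places at which it is unbounded. This set is finite, and it is nonempty by \ref{fg}(1). An embedding $j\colon K\to\Omega$ has $\tau(j)\neq0$ if and only if it induces a place in~$S$. This proves~(3).

Suppose $j$ induces $v\in S$, and use it to identify $K_v$ with a subfield of~$\Omega$. Then $f\in\cP_\sigma$ for some~$\sigma$, and $K$ is algebraic over $\sigma(F)$, by Step~2. So $\sigma(F)K$ is a local field, which is finite over both $\sigma(F)$ and~$K_v$. Any $\alpha\in\Aut(\Omega/K_v)$ is an isometry on this field, and $f=\alpha f\in\cP_{\alpha\sigma}$. Hence $\alpha\sigma$ is equivalent to~$\sigma$. Comparing absolute values, we see that $\alpha\sigma=\sigma$. Thus $\sigma(F)$ is purely inseparable over~$K_v$.

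So there is an embedding $\sigma_v$, equivalent to~$\sigma$, with $\sigma_v(t)\in K_v\smallsetminus K_v^p$. Then $K_v$ is finite and separable over $\sigma_v(F)$. Every $K$-valued element of $\cA_\tau$ is a $\sigma_v$-polynomial. Applying a $K_v$-linear projection $\Omega\to K_v$, we may take its coefficients in~$K_v$. This proves~(4). It also shows that the first component of $\tau(j')$ is $[j'\sigma_v]$, for every $j'$ that induces~$v$. This proves~(5).

\step{5}{Some large~$K$ satisfies {\upshape(1)}.}
Let $K_1$ be large. Choose $\alpha_0$ such that the first component of $\tau(\alpha_0)$ is $[\id]$. For $\beta\in\fG$, we have $\tau(\alpha_0\beta)=\tau(\alpha_0)$. So, by~(5), there are only finitely many restrictions $\beta|_{K_1}$, up to powers of~$\Fr$. Hence the perfect closures of the fields $\beta K_1$ generate the perfect closure of a global field $K_2\subset E_0$.

Any automorphism of this perfect closure takes $K_2$ to a field between $K_2^q$ and $K_2^{1/q}$, for some~$q$. Such a field has the form $K_2^{p^n}$. So the automorphism group is $\Aut(K_2)\times\langle\Fr\rangle$, and $\Aut(K_2)$ is finite. The image of~$\fG$ in it is $\Delta\times\langle\Fr\rangle$ for some subgroup $\Delta$ of $\Aut(K_2)$, and $\fG$ contains every automorphism of~$\Omega$ that fixes~$K_2$. Let $K$ be the fixed field of~$\Delta$.
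\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{joint}}]
Let $\iota$ and $\iota'$ be the admissible representations of~$\Gamma$ that are obtained from $G$ and~$G'$ as in Notation~\ref{iota}, with scalars extended to~$\Omega$. Decompose both of them as in \ref{pure}(1). The coordinate functions of the factors of~$\iota$ lie in $\cP_{\id}$, and those of the factors of~$\iota'$ lie in $\cP'_{\id}$. In particular, the factors with finite image are trivial.

Choose representatives $\tau_i$ for the orbits of $\Aut\Omega$ that contain the types of the pure factors. Let $K_i$ and $S_i$ be as in Proposition~\ref{field}. Each pure factor has the form $\alpha\pi$, where $\pi$ has one of the types~$\tau_i$.

\step{1}{Construction of~$\phi$.}
Fix~$i$, and take finitely many generators for the coordinate functions of each $\pi$ of type~$\tau_i$ that was just chosen. By \ref{field}(2), their two-sided translates and the $\Aut(\Omega/K_i)$-conjugates of these span a finite-dimensional space, which has a basis with values in $K_i^{1/q}$. The group $\Gamma$ acts on this space by translation. After applying a power of~$\Fr$ and changing the basis, we obtain a homomorphism $\phi_i\colon\Gamma\to\UT_N(K_i)$, such that
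\begin{itemize}
\item[(a)] the entries of $\phi_i$ are linear combinations of coordinate functions of pure representations of type~$\tau_i$, and
\item[(b)] each coordinate function of each chosen $\pi$ of type~$\tau_i$ has a $p$-power that is a polynomial in the entries of~$\phi_i$.
\end{itemize}
By \ref{field}(4) and C-density, $(\phi_i)_i$ extends to a C-polynomial homomorphism
$$\phi\colon G\to\prod_i\prod_{v\in S_i}\UT_N(K_{i,v}).$$
It also extends to a homomorphism $\phi'$ on~$G'$. The remaining steps apply equally to~$\phi'$.

\step{2}{The kernel of $\phi$ is $Z(G)$.}
Let $j\colon K_{i,v}\to\Omega$ be an $F$-embedding. By~(a), the entries of $j\phi_i$ are linear combinations of coordinate functions of admissible representations that are $\id$-polynomial. By \ref{factors}(2), these are invariant under $Z(G)$. So $Z(G)\subset\ker\phi$.

Conversely, let $\alpha\pi$ be a pure factor of~$\iota$, with $\pi$ of type~$\tau_i$. The first component of $\tau_i(\alpha)$ is $[\id]$. By \ref{field}(5), $\alpha$ agrees on~$K_i$ with one of these embeddings~$j$, up to a power of~$\Fr$. So (b) shows that each coordinate function of~$\iota$ has a $p$-power that is a polynomial in the entries of the maps $j\phi_i$. This is true on~$\Gamma$, hence on~$G$. Therefore $\ker\phi\subset\ker\iota=Z(G)$.

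\step{3}{Construction of the groups~$\bH_i$.}
Define Cartier coordinates on~$K_i$ by using an element of $K_i\smallsetminus K_i^p$ in place of~$t$. They extend continuously to each completion. Let $\bH_i$ be the Zariski closure of $\phi_i(\Gamma)$ in the $K_i$-group $\UT_N^{[q]}$, where $q$ is large.

The Cartier coordinates of a $K_i$-valued element of $\cA_{\tau_i}$ are again in $\cA_{\tau_i}$. Indeed, they are matrix coefficients with values in a finitely generated ring, they are bounded at each place outside~$S_i$, and they are C-polynomial at each place in~$S_i$. So the regular functions on~$\bH_i$ restrict to elements of $\cA_{\tau_i}$.

The Cartier coordinates of $K_{i,v}$ differ from those of the $F$-vector space $K_{i,v}$ by an $F$-linear map, because both systems convert multiplication by $a^q$ into multiplication by~$a$, for $a\in F$. So we may identify $\Res_{K_{i,v}/F}\bigl(\UT_N^{[q]}\bigr)$ with $\bigl(\Res_{K_{i,v}/F}\UT_N\bigr)^{[q]}$. We claim that the Zariski closure of $\phi(\Gamma)$, in these coordinates, is
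$$\bH=\prod_i\prod_{v\in S_i}\Res_{K_{i,v}/F}\bH_i.$$

Over~$\Omega$, this group is the product of the conjugates $j\bH_i$, where $j$ ranges over the $F$-embeddings of the fields $K_{i,v}$. The regular functions on $j\bH_i$ restrict injectively to elements of $\cA_{j\tau_i}$. By \ref{pure}(3), it suffices to show that the types $j\tau_i$ are distinct. For different~$i$, they are in different orbits. If $j\tau_i=j'\tau_i$, then \ref{field}(1) gives $j'=\Fr^nj$ on~$K_i$. So $j$ and~$j'$ induce the same place~$v$, and the equation holds on $K_{i,v}$. Restricting it to~$F$ gives $n=0$. This proves the claim.

Since $\Gamma$ is C-dense, Lemma~\ref{open} now shows that $\bH$ is split, and that $\phi$ is an open map from $G$ to $H=\bH(F)$. Over the separable extension $K_{i,v}$, the group $\bH_i$ is a quotient of~$\bH$, so it is split. Hence it is split over~$K_i$.

\step{4}{Completion of the proof.}
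By \ref{field}(3), the coordinates of $\phi_i(\Gamma)$ are bounded at each place outside~$S_i$, and are integral at all but finitely many places. So $\phi_i(\Gamma)$ is relatively compact in the group of points of~$\bH_i$ over the adeles away from~$S_i$. The integral points are open in this group. Hence a finite-index subgroup of $\phi(\Gamma)$ is contained in the discrete subgroup $\Lambda=\prod_i\bH_i(\cO_{S_i})$ of~$H$. This finite-index subgroup is cocompact in $\phi(G)$, so it also has finite index in $\phi(G)\cap\Lambda$.
\end{proof}

\end{document}
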